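# Dynamics on real Calabi–Yau manifolds: dense automorphism groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a real projective K3 surface whose automorphism group is $C^\infty$-dense in the group of all area-preserving diffeomorphisms of its real locus. Six involutions already generate a dense subgroup. This settles the case left open by the non-density theorems of Kollár–Mangolte and Moncet. A birational version holds for Calabi–Yau manifolds of every dimension $n\ge2$. For $n\ge4$, every smooth loop in the real locus of our examples is a limit of rational curves, although they are not uniruled.

**Contents.** 1. Introduction. 2. Herman's normal form and closed groups. 3. The algebraic Calabi–Yau construction. 4. A smoothing with a dense group. 5. Proofs of the main results. 6. A question on the parameters. Appendix A. The good locus and small resolutions.

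## 1. Introduction

A *real Calabi–Yau manifold* is a smooth, geometrically connected projective variety $X$ over $\mathbb R$ with trivial canonical bundle and $H^j(X,\mathcal O_X)=0$ for $0<j<\dim X$. In dimension two it is a real K3 surface. A *birational diffeomorphism* of $X$ is a real birational map which, together with its inverse, is regular at every real point. On a K3 surface these maps are exactly the real automorphisms.

A real generator $\Omega$ of $H^0(X,K_X)$ defines a smooth measure $\mu=|\Omega|$ on $X(\mathbb R)$. A birational diffeomorphism multiplies $\Omega$ by a constant and preserves the total mass of $\mu$. Hence it belongs to
$$\operatorname{Diff}_\mu(X(\mathbb R))=\{\phi\in\operatorname{Diff}^\infty(X(\mathbb R)):\phi_*\mu=\mu\}.$$

Kollár and Mangolte proved that the birational diffeomorphisms of a real rational surface are dense among all diffeomorphisms [KM1]. They pointed out that the invariant volume form rules this out for Calabi–Yau varieties. For surfaces, Moncet then studied density in the smaller group $\operatorname{Diff}_\mu$. He proved that it fails whenever an invariant called the *concordance* is positive [M1], [M2, Introduction and Chapter 10]. Under that assumption, the automorphism group of a K3 surface is even discrete. These results leave open whether the volume form can be the only obstruction.

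**Question 1.1.** Is there a real projective K3 surface $X$ with $X(\mathbb R)\neq\varnothing$ such that $\operatorname{Aut}_{\mathbb R}(X)$ is dense in $\operatorname{Diff}_\mu(X(\mathbb R))$?

Two later constructions show that discreteness can fail. Filip and Tosatti found K3 surfaces on which iterated commutators converge to the identity near the real locus [FT]. Cao found a K3 automorphism of positive entropy that acts on each of two real tori as a Diophantine rotation [Cao]. Its iterates have a two-dimensional compact closure. In another direction, Cantat and Dujardin studied orbits and stationary measures of large automorphism groups [CD1, CD2]. None of these works shows that the closure of an automorphism group can be infinite-dimensional.

We answer Question 1.1 affirmatively.

**Theorem A.** *There is a real projective K3 surface $X$ such that $X(\mathbb R)$ is a torus and $\operatorname{Aut}_{\mathbb R}(X)$ is dense in $\operatorname{Diff}_\mu(X(\mathbb R))$ for the $C^\infty$ topology.*

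This is the first case of a statement in all dimensions. Put $\mathbb T=\mathbb R/2\pi\mathbb Z$.

**Theorem B.** *For every $n\ge2$ there are a real Calabi–Yau manifold $X$ of dimension $n$, a real-analytic identification $X(\mathbb R)\simeq\mathbb T^n$, and a group $\Gamma$ of birational diffeomorphisms of $X$ with the following properties.*

1. ***Generators.*** *The group $\Gamma$ is generated by $3n$ involutions.*
2. ***Closure.*** *The $C^\infty$-closure of $\Gamma$ consists of all elements of $\operatorname{Diff}_\mu(X(\mathbb R))$ that are isotopic to a linear automorphism of $\mathbb T^n$.*
3. ***Full density.*** *For $n=2$ and $n=3$, the group $\Gamma$ is dense in $\operatorname{Diff}_\mu(X(\mathbb R))$.*

The main idea comes from [Cao]. There, a reducible surface carries explicit rotations on its real locus, and Herman's KAM theorem transports one of them to a smooth surface. We use such a rotation as a source of flows. It puts all translations of the torus in the closure of $\Gamma$. Conjugating these by the other elements of $\Gamma$ then produces every volume-preserving flow.

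The surfaces of [Cao] cannot serve for Theorem A. An automorphism preserving both real tori either preserves both orientations or reverses both. We therefore need a new model, with connected real locus and with enough mapping classes.

**Corollary 1.2.** *Let $X$ and $\Gamma$ be as in Theorem B.*

1. *For every $k$, each orbit of $\Gamma$ on the space of $k$-tuples of distinct real points is dense.*
2. *If $n=2$, the topological entropies of the automorphisms of $X$ on $X(\mathbb R)$ form a dense subset of $[0,\infty)$.*

Next we consider rational curves. Bochnak and Kucharz proved that smooth loops in a real rational variety can be approximated by rational curves [BK]. Kollár and Mangolte treated embedded curves on rational surfaces, and conjectured approximation for rationally connected varieties [KM2]. The next result shows that this property does not force a variety to be uniruled.

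**Corollary 1.3.** *Let $X$ be the manifold constructed for Theorem B.*

1. *If $n=2$, every non-contractible smooth simple closed curve in $X(\mathbb R)$ is a $C^\infty$-limit of real loci of smooth rational curves in $X$.*
2. *If $n\ge4$, every smooth map $\mathbb P^1(\mathbb R)\to X(\mathbb R)$ is a $C^\infty$-limit of real morphisms $\mathbb P^1\to X$.*

**Sketch of the proof.** We use triple covers of $(\mathbb P^1)^n$ of the form
$$w^3+qw=tA_a.$$
The form $q$ is positive on the real points, so the real locus is a single torus. Forgetting one factor of $(\mathbb P^1)^n$ gives a fibration by plane cubics. We choose $A_a$ reducible, so that each of these $n$ fibrations has three real sections. The group laws give $3n$ involutions (§3).

At $t=0$ the cover is reducible, and the involutions become affine maps of $\mathbb T^n$. Their linear parts generate $\operatorname{GL}_n(\mathbb Z)$. One word in them is a translation whose vector we control through the parameter $a$ (§4.1). For small $t\ne0$, we adjust $a$ so that this word is conjugate to a Diophantine translation.

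In the conjugating coordinates, the Lie algebra of $\overline\Gamma$ is translation invariant, so it splits into Fourier modes. A computation at order $t^2$ exhibits one non-constant mode. The almost linear elements of $\Gamma$ move it to a generating set of modes (§4.2).

The smoothing pencil and the elimination of Herman's correction term follow [Cao]. Earlier, Moncet had applied Herman's theorem to a birational diffeomorphism [M2]. Proving density by decomposing a Lie algebra under a compact group goes back to Lukackiĭ; see [KM1, §2]. Our contribution is the triple cover model and the passage from one linearizable element to a dense group.

Section 2 contains the analytic tools, and Section 3 constructs the family. Section 4 carries out the smoothing, and Section 5 deduces the results above. Section 6 records what remains open. Appendix A resolves the singularities that appear for $n\ge3$.

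**Notation and conventions.** Groups of diffeomorphisms carry the $C^\infty$ topology. We write $R_b$ for the translation of $\mathbb T^n$ by $b$, and $e_1,\dots,e_n$ for the standard basis. Fourier coefficients $\widehat V(k)$ are taken with respect to normalized Lebesgue measure. For $k\in\mathbb Z^n$, put $k^\perp=\{\xi\in\mathbb C^n:k\cdot\xi=0\}$. An estimate $O(t^m)$ for maps on $\mathbb T^n$ holds in every $C^r$ norm, locally uniformly in the other parameters.

## 2. Herman's normal form and closed groups

### 2.1. Elimination of the correction term

A vector $\beta\in\mathbb R^n$ is *Diophantine* if there are $\gamma,\tau>0$ with $|e^{ik\cdot\beta}-1|\ge\gamma|k|^{-\tau}$ for all $k\in\mathbb Z^n\setminus\{0\}$. Such vectors are dense in $\mathbb R^n$. For each of them, the powers of $R_\beta$ are dense in the group of translations.

**Theorem 2.1** (Herman [H, Annexe, Théorème 2.2]; see also [Bos]). *Let $\beta$ be Diophantine. There are a neighborhood $\mathcal U$ of $R_\beta$ in $\operatorname{Diff}^\infty(\mathbb T^n)$ and a continuous map*
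$$\mathcal U\to\mathbb R^n\times\operatorname{Diff}^\infty(\mathbb T^n),\qquad g\mapsto(\vartheta(g),\psi_g),$$
*which sends $R_\beta$ to $(0,\mathrm{id})$ and satisfies $g=R_{\vartheta(g)}\circ\psi_g\circ R_\beta\circ\psi_g^{-1}$.*

If $b$ is close to $\beta$, then $\vartheta(R_b)=b-\beta$. Indeed, two translations that are conjugate by a map homotopic to the identity are equal.

The next lemma is the parameter selection of [Cao, §4.2], with an added estimate on the conjugacy.

**Lemma 2.2.** *Let $\beta$ be Diophantine. Let $T_{b,t}$ be a smooth family of diffeomorphisms of $\mathbb T^n$, defined for $(b,t)$ near $(\beta,0)$, with $T_{b,t}=R_b+O(t^2)$. For all small $t$ there are $b(t)\in\mathbb R^n$ and a diffeomorphism $\psi_t$ such that*
$$T_{b(t),t}=\psi_t\circ R_\beta\circ\psi_t^{-1},\qquad \lim_{t\to0}b(t)=\beta,\qquad \psi_t=\mathrm{id}+O(t^2).$$

*Proof.* Fix a small closed ball centered at $\beta$. On it, the continuous map $b\mapsto b-\vartheta(T_{b,t})$ converges uniformly to the constant $\beta$ as $t\to0$. By Brouwer's theorem, it has a fixed point $b(t)$ for small $t$, and $b(t)\to\beta$. Theorem 2.1 gives the conjugacy, with $\psi_t\to\mathrm{id}$.

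Write $\psi_t=\mathrm{id}+v$ and $T_{b(t),t}=R_{b(t)}+u$, where $u=O(t^2)$. The conjugacy equation reads
$$v(\theta+\beta)-v(\theta)=b(t)-\beta+u(\psi_t(\theta)).$$
The maps $\psi_t$ are bounded in every $C^r$ norm, so $u\circ\psi_t=O(t^2)$. Taking Fourier coefficients and using the Diophantine condition gives $v-\widehat v(0)=O(t^2)$. It remains to replace $\psi_t$ by $\psi_t\circ R_{-\widehat v(0)}$. ∎

### 2.2. Closed groups containing the translations

For a closed subgroup $G\subset\operatorname{Diff}^\infty(\mathbb T^n)$, let $\mathfrak g$ be the set of smooth vector fields whose flows lie in $G$. The following lemma is standard; compare [BT].

**Lemma 2.3.** *The set $\mathfrak g$ is a closed Lie algebra, invariant under $G$. The flow of a smooth time-dependent vector field with values in $\mathfrak g$ lies in $G$.*

*Proof.* Clearly $\mathfrak g$ is closed, $G$-invariant and stable under real scalars. Let $V,W\in\mathfrak g$. The product $(\exp(sV/m)\exp(sW/m))^m$ is the time-$s$ map of a field that alternates between $2W$ and $2V$. By Gronwall's inequality, these products are bounded in every $C^r$ norm, uniformly in $m$. They converge uniformly to $\exp(s(V+W))$, and hence converge in $C^\infty$. So $V+W\in\mathfrak g$.

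The same argument, with piecewise constant approximations in time, proves the last assertion. Finally, $[V,W]$ is the derivative at $s=0$ of the path $\exp(sV)^*W$ in the closed subspace $\mathfrak g$. ∎

Now suppose that $G$ preserves Lebesgue measure and contains all translations. Put $\mathfrak g_{\mathbb C}=\mathfrak g\otimes\mathbb C$. For $k\in\mathbb Z^n$, define
$$\mathfrak g_k=\{\xi\in\mathbb C^n:e^{ik\cdot\theta}\xi\in\mathfrak g_{\mathbb C}\}.$$
Then $\mathfrak g_0=\mathbb C^n$ and $\mathfrak g_{-k}=\overline{\mathfrak g_k}$. The fields in $\mathfrak g$ are divergence free, so $\mathfrak g_k\subset k^\perp$. The field $e^{ik\cdot\theta}\widehat V(k)$ is a weighted average of translates of $V$. Therefore
$$\widehat V(k)\in\mathfrak g_k\qquad\text{for every }V\in\mathfrak g_{\mathbb C}.\tag{2.1}$$

**Proposition 2.4.** *Let $n\ge2$ and let $G$ be as above. Suppose that $\mathfrak g_{e_j}=e_j^\perp$ for $j=1,\dots,n$. Then $G$ contains every Lebesgue-preserving diffeomorphism isotopic to the identity.*

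*Proof.* Let $S$ be the set of $k\ne0$ with $\mathfrak g_k=k^\perp$. It is symmetric and contains $e_1,\dots,e_n$. We have
$$[e^{ik\cdot\theta}\xi,\;e^{il\cdot\theta}\eta]=i\,e^{i(k+l)\cdot\theta}\bigl((l\cdot\xi)\eta-(k\cdot\eta)\xi\bigr).$$

Let $k,l\in S$ be linearly independent. Choose $\xi\in k^\perp$ with $l\cdot\xi=1$. Letting $\eta$ range over $k^\perp\cap l^\perp$ shows that this space, of dimension $n-2$, lies in $\mathfrak g_{k+l}$. Now choose $\eta\in l^\perp$ with $k\cdot\eta=1$. Then $\eta-\xi$ belongs to $\mathfrak g_{k+l}$ but not to $k^\perp$. Hence $\dim\mathfrak g_{k+l}=n-1$, and $k+l\in S$.

Next let $k,l\in S$ be collinear with $k+l\neq0$. Choose $m\in S$ outside their line. By the previous case, the vectors $k+m$, $(k+m)+l$ and $(k+m+l)-m$ belong to $S$ in turn. Thus $S\cup\{0\}$ is a group, and it equals $\mathbb Z^n$.

So $\mathfrak g$ contains all real divergence-free trigonometric polynomial fields. Being closed, it contains all smooth divergence-free fields. By Moser's theorem with parameters [Mo], a volume-preserving diffeomorphism isotopic to the identity is the endpoint of a smooth volume-preserving isotopy. Lemma 2.3 concludes the proof. ∎

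## 3. The algebraic Calabi–Yau construction

### 3.1. The real family

Fix $n\ge2$. Let $P=(\mathbb P^1)^n$, with coordinates $[x_j:y_j]$, and let $L=\mathcal O_P(1,\dots,1)$. We identify $P(\mathbb R)$ with $\mathbb T^n$ by
$$(x_j,y_j)=\bigl(\cos(\theta_j/2),\sin(\theta_j/2)\bigr),$$
and we evaluate multihomogeneous forms at these representatives. It is convenient to set $\theta_0=\theta_{n+1}=0$ and $(x_0,y_0)=(x_{n+1},y_{n+1})=(1,0)$.

For $a\in\mathbb R^{n+1}$ and $1\le j\le n+1$, put
$$d_j=\cos\tfrac{a_j}2\,(x_{j-1}y_j-y_{j-1}x_j)-\sin\tfrac{a_j}2\,(x_{j-1}x_j+y_{j-1}y_j).$$
Define
$$A_a=y_1\cdots y_n\,d_1\cdots d_{n+1},\qquad q_0=\prod_{j=1}^n(x_j^2+y_j^2).$$
The $j$-th variable occurs in exactly three factors of $A_a$, namely $y_j$, $d_j$ and $d_{j+1}$. Thus $A_a\in H^0(P,L^3)$ and $q_0\in H^0(P,L^2)$. On the real locus,
$$q_0=1,\qquad A_a=\prod_{j=1}^n\sin\frac{\theta_j}2\;\prod_{j=1}^{n+1}\sin\frac{\theta_j-\theta_{j-1}-a_j}2.\tag{3.1}$$

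For $q\in H^0(P,L^2)$ and $t\in\mathbb R$, let $Y$ be the hypersurface
$$w^3+qw=tA_a\tag{3.2}$$
in the total space of $L$. It is a finite triple cover $\pi\colon Y\to P$. We call $(q,a,t)$ *good* if $t\ne0$ and the following hold over $\mathbb C$.

- The divisors of $q$ and of the $2n+1$ factors of $A_a$ are smooth, and their sum has simple normal crossings.
- The hypersurface $Y$ is smooth outside $\{w=0\}$.

The next proposition is proved in Appendix A.

**Proposition 3.1.**

1. *For a good real parameter, the singular locus of $Y$ has codimension at least three. There are a real Calabi–Yau manifold $X$ and a real birational morphism $X\to Y$ that is an isomorphism over the smooth locus.*
2. *There are a real form $q_1\in H^0(P,L^2)$ and a nonzero real-analytic function $c\colon\mathbb R^{n+1}\to\mathbb C$ with the following property. For every compact set $B\subset\{c\ne0\}$ there is $\delta>0$ such that $(q_0+t^4q_1,a,t)$ is good whenever $a\in B$ and $0<|t|<\delta$.*

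From now on, $q=q_0+t^4q_1$, and $|t|$ is small enough that $q>0$ on $P(\mathbb R)$.

### 3.2. The real locus and its involutions

Over a real point of $P$, the left side of (3.2) has positive derivative in $w$. So the equation has exactly one real root, and this root is simple. Hence $Y(\mathbb R)$ lies in the smooth locus, and $\pi$ identifies it real-analytically with $\mathbb T^n$. This remains true at $t=0$. For a good parameter, we obtain $X(\mathbb R)=Y(\mathbb R)\simeq\mathbb T^n$.

The Poincaré residue of (3.2) is a constant multiple of
$$\Omega=\frac{\bigwedge_j 2(x_j\,dy_j-y_j\,dx_j)}{3w^2+q}.$$
On the real locus it equals $h\,d\theta_1\wedge\dots\wedge d\theta_n$, where $h=(3w^2+q)^{-1}$. The function $h$ is positive and real-analytic in $(a,t,\theta)$. Since $w=tA_a+O(t^3)$,
$$h=1-3t^2A_a^2+O(t^4).\tag{3.3}$$

For $1\le j\le n$, define
$$\varphi_j(\theta)=2\pi\,\frac{\int_0^{\theta_j}h\,d\theta_j}{\int_0^{2\pi}h\,d\theta_j},\tag{3.4}$$
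where the other coordinates are held fixed. Let $\Phi_j$ be the diffeomorphism of $\mathbb T^n$ that replaces $\theta_j$ by $\varphi_j(\theta)$. By (3.3), $\Phi_j=\mathrm{id}+O(t^2)$. Put
$$s_j^0=0,\qquad s_j^-=\theta_{j-1}+a_j,\qquad s_j^+=\theta_{j+1}-a_{j+1}.$$
For $\epsilon\in\{0,-,+\}$, let $\sigma_j^\epsilon$ be the involution of $\mathbb T^n$ that changes only the $j$-th coordinate and satisfies
$$\varphi_j\circ\sigma_j^\epsilon=\varphi_j\big|_{\theta_j=s_j^\epsilon}-\varphi_j\pmod{2\pi}.\tag{3.5}$$
These maps are real-analytic in $(a,t,\theta)$, whether or not the parameter is good.

**Proposition 3.2.** *For a good parameter, each $\sigma_j^\epsilon$ is the restriction of a birational diffeomorphism of $X$.*

*Proof.* Forget the $j$-th factor of $P$. This gives a morphism $Y\to(\mathbb P^1)^{n-1}$ whose fibers are plane cubics in the coordinates $[x_j:y_j:w]$. The singular locus of $Y$ has dimension at most $n-3$, so the generic fiber is smooth. The loci $\{w=y_j=0\}$, $\{w=d_j=0\}$ and $\{w=d_{j+1}=0\}$ are real sections. Their real points are given by $\theta_j=s_j^0$, $s_j^-$ and $s_j^+$.

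Take the first section as the origin of the generic fiber. For each of the three sections $s$, the map $p\mapsto s-p$ is a real birational involution of $X$.

The real locus of a smooth real fiber is the circle with coordinate $\theta_j$. The invariant differential of the fiber restricts on it to a multiple of $h\,d\theta_j$. Hence $\varphi_j$ is a group isomorphism from this circle onto $\mathbb T$. So $p\mapsto s-p$ agrees with (3.5) on a dense open subset of $X(\mathbb R)$.

The real-analytic map $\sigma_j^\epsilon$ extends holomorphically to a neighborhood of $X(\mathbb R)$. By the identity theorem, the extension agrees there with the birational involution. A rational map that extends holomorphically across a smooth point is regular at that point. This proves the proposition. ∎

We denote by $\Gamma$ the group generated by the $3n$ involutions $\sigma_j^\epsilon$.

## 4. A smoothing with a dense group

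This section proves the following statement.

**Theorem 4.1.** *For every sufficiently small $t\ne0$, there is $a(t)\in\mathbb R^{n+1}$ with the following property. The parameter $(q_0+t^4q_1,a(t),t)$ is good, and $\overline\Gamma$ contains every element of $\operatorname{Diff}_\mu(X(\mathbb R))$ isotopic to the identity.*

### 4.1. Dynamics on the singular models

At $t=0$, the hypersurface $Y$ is the union of $\{w=0\}$ and $\{w^2+q_0=0\}$. The second component has no real point. We have $h=1$, and (3.5) becomes
$$\sigma_j^0\colon\theta_j\mapsto-\theta_j,\qquad \sigma_j^-\colon\theta_j\mapsto\theta_{j-1}+a_j-\theta_j,\qquad \sigma_j^+\colon\theta_j\mapsto\theta_{j+1}-a_{j+1}-\theta_j.$$
For small $t$, every fixed word in the involutions differs by $O(t^2)$ from the affine map it defines at $t=0$. We call that affine map the *model* of the word.

Define the words
$$U_j=\sigma_j^-\sigma_j^0,\qquad T_1=U_1^2,\qquad T_j=(U_j\sigma_{j-1}^0)^2\quad(j\ge2),\qquad T=T_1\cdots T_n.$$

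**Lemma 4.2.** *The linear parts of the models generate $\operatorname{GL}_n(\mathbb Z)$. The model of $T$ is the translation by $2(a_1,\dots,a_n)$.*

*Proof.* The model of $U_j$ is $\theta_j\mapsto\theta_j+\theta_{j-1}+a_j$. That of $\sigma_j^+\sigma_j^0$ is $\theta_j\mapsto\theta_j+\theta_{j+1}-a_{j+1}$. Their linear parts include all elementary matrices with adjacent indices, and these generate $\operatorname{SL}_n(\mathbb Z)$. The model of $\sigma_1^0$ has determinant $-1$.

For $j\ge2$, the model of $\sigma_{j-1}^0U_j\sigma_{j-1}^0$ is $\theta_j\mapsto\theta_j-\theta_{j-1}+a_j$. So the model of $T_j$ is the translation by $2a_je_j$. The same holds for $j=1$, since $\theta_0=0$. ∎

The model of $U_1$ is the translation by $a_1e_1$. We need its first correction. By (3.5),
$$U_1=\Phi_1^{-1}\circ N\circ\Phi_1,\qquad N(\theta)=\theta+\rho(\theta_2,\dots,\theta_n)\,e_1,\tag{4.1}$$
where $\rho=\varphi_1|_{\theta_1=a_1}$. Equations (3.3) and (3.4) give
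$$\rho=a_1-3t^2K_a+O(t^4),\qquad K_a=\int_0^{a_1}A_a^2\,d\theta_1-\frac{a_1}{2\pi}\int_0^{2\pi}A_a^2\,d\theta_1.\tag{4.2}$$
Regard $K_a$ as a function on $\mathbb T^n$, and put $m(a)=\widehat{K_a}(e_2)$.

**Lemma 4.3.** *The real-analytic function $m$ is not identically zero.*

*Proof.* Take $a_1=\pi$ and put $s=\theta_2-a_2$. Let $A'$ be the product of the factors in (3.1) that do not involve $\theta_1$. Then
$$A_a^2=\tfrac18\sin^2\theta_1\,\bigl(1-\cos(\theta_1-s)\bigr)\,A'^2.$$
Consequently,
$$K_a=\frac12\Bigl(\int_0^\pi-\int_\pi^{2\pi}\Bigr)A_a^2\,d\theta_1=-\frac{A'^2}{8}\int_0^\pi\sin^2\theta_1\cos(\theta_1-s)\,d\theta_1=-\frac{A'^2}{6}\sin s.$$
The integral of $K_a\sin(\theta_2-a_2)$ over $\mathbb T^n$ is therefore negative. Since $K_a$ is real, $m(a)\ne0$. ∎

### 4.2. From one rotation to all flows

*Proof of Theorem 4.1.* We first linearize $T$. We then find one Fourier mode in the Lie algebra of $\overline\Gamma$, and finally verify the hypothesis of Proposition 2.4.

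**Step 1: the choice of parameters.** By Proposition 3.1(2) and Lemma 4.3, there is a closed ball $B\subset\mathbb R^{n+1}$ on which neither $c$ nor $m$ vanishes. Choose $a^0$ in its interior such that $\beta=2(a_1^0,\dots,a_n^0)$ is Diophantine. Keep $a_{n+1}=a_{n+1}^0$ fixed, and use $b=2(a_1,\dots,a_n)$ as the parameter. By Lemma 4.2, $T=R_b+O(t^2)$.

Lemma 2.2 gives parameters $a(t)\to a^0$ and diffeomorphisms $\psi_t=\mathrm{id}+O(t^2)$ such that
$$\psi_t^{-1}\circ T\circ\psi_t=R_\beta\qquad\text{at the parameter }(a(t),t).$$
For small $t\neq0$ we have $a(t)\in B$, so this parameter is good.

Let $G$ be the closure of $\psi_t^{-1}\Gamma\psi_t$. It contains $R_\beta$, and hence all translations. It preserves the measure $\psi_t^*\mu$, which is therefore a multiple of Lebesgue measure. Thus §2.2 applies to $G$. The spaces $\mathfrak g_k$ below depend on $t$.

**Step 2: one Fourier mode.** Put $f=\psi_t^{-1}U_1\psi_t\in G$. Write $\chi=\Phi_1\circ\psi_t=\mathrm{id}+v$, so that $v=O(t^2)$. By (4.1), $f=\chi^{-1}\circ N\circ\chi$. Using (4.2), with $a=a(t)$, we obtain $f(\theta)=\theta+a_1e_1+u(\theta)$, where
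$$u(\theta)=-3t^2K_a(\theta)\,e_1+v(\theta)-v(\theta+a_1e_1)+O(t^4).$$
Translation by $a_1e_1$ does not change the Fourier coefficient at $e_2$. The two terms involving $v$ therefore cancel in that coefficient, and
$$\widehat u(e_2)=-3t^2m(a)\,e_1+O(t^4).$$

The constant field $e_2$ belongs to $\mathfrak g$. Hence so does its pullback
$$f^*e_2=(I+Du)^{-1}e_2=e_2-\partial_2u+O(t^4).$$
The Fourier coefficient of this field at $e_2$ is $3it^2m(a)\,e_1+O(t^4)$. Since $m(a^0)\neq0$, (2.1) gives vectors
$$\xi_t\in\mathfrak g_{e_2}\qquad\text{with}\qquad \lim_{t\to0}\xi_t=e_1.$$

**Step 3: a generating set of modes.** Let $j\ne r$ be two indices. Choose a permutation matrix $M$ with $Me_2=e_j$ and $Me_1=e_r$. By Lemma 4.2, there is a word whose model has linear part $M$. Evaluate this word at $(a(t),t)$ and conjugate it by $\psi_t$. This gives $g_t\in G$, converging as $t\to0$ to an affine map $\theta\mapsto M\theta+p$.

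The field $(g_t)_*(e^{i\theta_2}\xi_t)$ belongs to $\mathfrak g_{\mathbb C}$. It converges uniformly to $e^{i(\theta_j-p_j)}e_r$. By (2.1), the space $\mathfrak g_{e_j}$ contains vectors converging to $e_r$.

Only finitely many pairs $(j,r)$ occur. So for all small $t\ne0$, each $\mathfrak g_{e_j}$ contains $n-1$ independent vectors, and hence equals $e_j^\perp$. Apply Proposition 2.4 and conjugate back by $\psi_t$. ∎

## 5. Proofs of the main results

*Proof of Theorems A and B.* Take $X$ and $\Gamma$ at a parameter given by Theorem 4.1. Property (1) holds by Proposition 3.2.

Deforming $t$ to $0$ with $a$ fixed shows that every word is isotopic to its model. So every element of $\Gamma$ is isotopic to a linear automorphism. The same is true of every element of $\overline\Gamma$, because isotopy classes are open.

Conversely, let $\phi\in\operatorname{Diff}_\mu(X(\mathbb R))$ be isotopic to a linear automorphism. By Lemma 4.2, some $\gamma\in\Gamma$ is isotopic to $\phi$. Theorem 4.1 gives $\gamma^{-1}\phi\in\overline\Gamma$. This proves (2).

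For $n=2,3$, every diffeomorphism of $\mathbb T^n$ is isotopic to a linear automorphism. See [EE] for $n=2$, and [W] together with [Ce] for $n=3$. This proves (3).

For $n=2$, the manifold $X$ is a K3 surface, so its birational self-maps are automorphisms. Theorem A follows. ∎

*Proof of Corollary 1.2.* Volume-preserving isotopies act transitively on $k$-tuples of distinct points [Boo]. This gives (1).

Topological entropy is continuous on the $C^\infty$ diffeomorphisms of a closed surface [Ka, N]. The identity component of $\operatorname{Diff}_\mu(\mathbb T^2)$ contains the identity, a map of positive entropy, and all powers of that map. Being connected, it realizes every entropy in $[0,\infty)$. Now (2) follows from Theorem A. ∎

*Proof of Corollary 1.3.* The subvariety $Z=\{w=y_n=0\}\subset Y$ is isomorphic to $(\mathbb P^1)^{n-1}$. Its real locus is the subtorus $\{\theta_n=0\}$.

Suppose that $n=2$. Then $X=Y$, and $Z$ is a smooth rational curve. For a non-contractible simple closed curve $C$, choose a diffeomorphism $\mathbb T^2\to X(\mathbb R)$ sending $\{\theta_2=0\}$ to $C$. Let $\kappa\,d\theta$ be the pullback of $\mu$. Consider the map
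$$(\theta_1,\theta_2)\longmapsto2\pi\left(\frac{\int_0^{\theta_1}\int_0^{2\pi}\kappa\,d\theta_2\,d\theta_1}{\int_{\mathbb T^2}\kappa\,d\theta},\ \frac{\int_0^{\theta_2}\kappa\,d\theta_2}{\int_0^{2\pi}\kappa\,d\theta_2}\right).$$
It preserves $\{\theta_2=0\}$ and sends $\kappa\,d\theta$ to a multiple of Lebesgue measure. Applying this to both $C$ and $Z(\mathbb R)$ gives $\phi\in\operatorname{Diff}_\mu(X(\mathbb R))$ with $\phi(Z(\mathbb R))=C$. Approximating $\phi$ by automorphisms proves (1).

Suppose now that $n\ge4$. Let $\mathcal R$ be the closure of the set of loops defined by real morphisms $\mathbb P^1\to X$. A rational map from $\mathbb P^1$ to $X$ is a morphism, so $\mathcal R$ is invariant under $\Gamma$, and hence under $\overline\Gamma$. Every smooth self-map of $\mathbb P^1(\mathbb R)$ is a $C^\infty$-limit of real rational functions [BK]. Thus $\mathcal R$ contains every loop in $Z(\mathbb R)$.

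Embedded loops are dense, so it suffices to show that an embedded loop $\ell_1$ belongs to $\mathcal R$. After applying an element of $\Gamma$, we may assume that its homotopy class lies in $\mathbb Ze_1$. Since $n-1\ge3$, this class contains an embedded loop $\ell_0$ in $Z(\mathbb R)$. Since $n\ge4$, general position gives an isotopy of embeddings $\ell_s$ from $\ell_0$ to $\ell_1$.

We extend this isotopy to a volume-preserving one. Contracting $\Omega$ with $\partial_s\ell_s$ gives an $(n-1)$-form $\alpha_s$ at the points of the curve $\ell_s$. Take local coordinates $(z_0,\dots,z_{n-1})$, depending smoothly on $s$, in which the curve is $\{z_1=\dots=z_{n-1}=0\}$. Since $n-1\ge2$, we can write $\alpha_s=\sum_{j\ge1}dz_j\wedge\alpha_{s,j}$, with coefficients depending only on $(s,z_0)$.

The form $\eta_s=\sum_{j\ge1}z_j\alpha_{s,j}$ vanishes along the curve, and $d\eta_s=\alpha_s$ there. Both properties survive a partition of unity, so we may take $\eta_s$ to be globally defined. The field $V_s$ given by $\iota_{V_s}\Omega=d\eta_s$ preserves $\mu$, and its flow carries $\ell_0$ to $\ell_s$. This flow lies in $\overline\Gamma$. Hence $\ell_1\in\mathcal R$, which proves (2). ∎

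## 6. A question on the parameters

The parameter $a(t)$ comes from a fixed point theorem, and we have no control over its arithmetic.

**Question 6.1.** Does the conclusion of Theorem 4.1 hold for almost every $(a,t)$ in some open set? Does it hold for a member of the family defined over $\mathbb Q$?

Two other limitations should be noted. For $n\ge4$, we say nothing about isotopy classes of $\mathbb T^n$ that contain no linear map. For $n=3$, knotting obstructs the isotopy used in Corollary 1.3(2), and we do not know whether that statement remains true.

## Appendix A. The good locus and small resolutions

*Proof of Proposition 3.1(1).* Let $p\in Y$ be a point with $w=0$. If $q(p)\ne0$, the derivative of (3.2) in $w$ is nonzero, so $Y$ is smooth at $p$.

Otherwise, put $z=w^2+q$, and let $F_1,\dots,F_r$ be local equations of the factors of $A_a$ that vanish at $p$. By the normal crossing condition, $w,z,F_1,\dots,F_r$ are part of a coordinate system. After absorbing a unit, the equation of $Y$ becomes
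$$wz=F_1\cdots F_r.\tag{A.1}$$
It is singular exactly where $w$, $z$ and at least two of the $F_j$ vanish. This locus has codimension at least three in $Y$. In particular, $Y$ is normal, and it is smooth if $n=2$.

Each factor $F$ of $A_a$ gives a real Weil divisor $\{w=F=0\}$ on $Y$. Blow up these divisors one after another, taking strict transforms, and call the result $X$. This changes nothing over the smooth locus, where the divisors are Cartier.

In (A.1), the blow-up of $(w,F_1)$ has two charts. In the chart $F_1=wF_1'$, the equation is $z=F_1'F_2\cdots F_r$, which is smooth. In the chart $w=F_1w'$, it is $w'z=F_2\cdots F_r$, and the remaining divisors are $\{w'=F_j=0\}$. By induction on $r$, the projective variety $X$ is smooth. Each blow-up has fibers of dimension at most one over a set of codimension at least three. So $X\to Y$ contracts no divisor.

Adjunction gives $\omega_Y=\pi^*(K_P\otimes L^2)\simeq\mathcal O_Y$. Hence $K_X$ is trivial. The singularities (A.1) are toric, and therefore rational. Thus
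$$H^j(X,\mathcal O_X)=H^j(Y,\mathcal O_Y)=H^j(P,\mathcal O_P\oplus L^{-1}\oplus L^{-2}).$$
By the Künneth formula, this space has dimension one for $j=0$ and vanishes for $0<j<n$. So $X$ is a real Calabi–Yau manifold. ∎

*Proof of Proposition 3.1(2).* We first show that good parameters are dense. Use the coordinates $\zeta_j=(x_j+iy_j)/(x_j-iy_j)$, with $\zeta_0=\zeta_{n+1}=1$. The factors of $A_a$ define the smooth divisors
$$\{\zeta_j=1\}\quad(1\le j\le n),\qquad\{\zeta_j=e^{ia_j}\zeta_{j-1}\}\quad(1\le j\le n+1).$$
View them as edges of a graph on the vertices $0,\dots,n$, with $n+1$ identified to $0$. The first kind joins $0$ to $j$, and the second joins $j-1$ to $j$.

A set of edges without cycles has transverse intersection, isomorphic to a product of projective lines. Every cycle passes through $0$. Its divisors can meet only if some sum $a_j+a_{j+1}+\dots+a_r$ lies in $2\pi\mathbb Z$. If no such sum does, the divisor of $A_a$ has simple normal crossings.

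Fix such an $a$ and any $t\ne0$. By Bertini's theorem, the divisor of a general $q$ is smooth and transverse to all the strata. On $\{w\ne0\}$, the linear system spanned by $w^3-tA_a$ and $w\,H^0(P,L^2)$ has no base point. So $Y$ is smooth there for general $q$.

Now let $q$ and $t$ be complex, and let each pair $(\cos\frac{a_j}2,\sin\frac{a_j}2)$ range over the complexified unit circle. The parameters then form an irreducible affine variety in which the real points are Zariski dense. The good parameters form a constructible subset, which we have just shown to be dense. Hence there is a nonzero regular function $\Delta$ such that every parameter with $\Delta\neq0$ is good.

The last step is the pencil argument of [Cao, §4.2]. Choose a real parameter $(q^*,a^*,t^*)$ with $\Delta\ne0$, and put $q_1=(q^*-q_0)/(t^*)^4$. The function $\Delta(q_0+t^4q_1,a,t)$ is a polynomial in $t$ whose coefficients are real-analytic in $a$. It does not vanish at $(a^*,t^*)$. We can therefore write it as $t^k\bigl(c(a)+O(t)\bigr)$ with $c\not\equiv0$. On a compact set where $c$ has no zero, it is nonzero for all sufficiently small $t\ne0$. ∎

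## References

[BK] J. Bochnak and W. Kucharz, *The Weierstrass approximation theorem for maps between real algebraic varieties*, Math. Ann. 314 (1999).

[Boo] W. M. Boothby, *Transitivity of the automorphisms of certain geometric structures*, Trans. Amer. Math. Soc. 137 (1969).

[Bos] J.-B. Bost, *Tores invariants des systèmes dynamiques hamiltoniens*, Séminaire Bourbaki, exposé 639, Astérisque 133–134 (1986).

[BT] P. Berger and D. Turaev, *Generators of groups of Hamiltonian maps*, arXiv:2210.14710.

[Cao] J. Cao, *Dynamics on projective K3 surfaces: Herman rings*, arXiv:2609.38013.

[CD1] S. Cantat and R. Dujardin, *Random dynamics on real and complex projective surfaces*, arXiv:2006.04394.

[CD2] S. Cantat and R. Dujardin, *Hyperbolicity for large automorphism groups of projective surfaces*, arXiv:2211.02418.

[Ce] J. Cerf, *Sur les difféomorphismes de la sphère de dimension trois ($\Gamma_4=0$)*, Lecture Notes in Math. 53, Springer, 1968.

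[EE] C. J. Earle and J. Eells, *A fibre bundle description of Teichmüller theory*, J. Differential Geom. 3 (1969).

[FT] S. Filip and V. Tosatti, *Gaps in the support of canonical currents on projective K3 surfaces*, arXiv:2302.08633.

[H] M. R. Herman, *Sur la conjugaison différentiable des difféomorphismes du cercle à des rotations*, Publ. Math. IHÉS 49 (1979).

[Ka] A. Katok, *Lyapunov exponents, entropy and periodic orbits for diffeomorphisms*, Publ. Math. IHÉS 51 (1980).

[KM1] J. Kollár and F. Mangolte, *Cremona transformations and diffeomorphisms of surfaces*, Adv. Math. 222 (2009); arXiv:0809.3720.

[KM2] J. Kollár and F. Mangolte, *Approximating curves on real rational surfaces*, J. Algebraic Geom. 25 (2016).

[M1] A. Moncet, *Real versus complex volumes on real algebraic surfaces*, Int. Math. Res. Not. (2012); arXiv:1106.2074.

[M2] A. Moncet, *Géométrie et dynamique sur les surfaces algébriques réelles*, thesis, Université de Rennes 1, 2012; arXiv:1207.0390.

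[Mo] J. Moser, *On the volume elements on a manifold*, Trans. Amer. Math. Soc. 120 (1965).

[N] S. Newhouse, *Continuity properties of entropy*, Ann. of Math. 129 (1989).

[W] F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. 87 (1968).
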